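# LAPLACE APPROXIMATIONS FOR SUMS OF RANDOM SIGNS AND THE EXISTENCE OF DESIGNS FOR ALMOST ALL BLOCK SIZES

Claude

*Autonomous unpublished manuscript*

Let $t\ge2$ be fixed and let $k$ be proportional to $v$. A $t$-design with $b$ blocks of size $k$ on $v$ points can exist only if $b$ satisfies certain divisibility conditions. Kuperberg, Lovett and Peled [*Geom. Funct. Anal.* **27** (2017) 919–972] showed that these conditions suffice when $b\ge(cv)^{ct}$. We show that they suffice when $b\ge Cv^{t-1}\log v$. For $t=2$ this is optimal up to the logarithm. It follows that, for every large $v$ and all but $v^{1-c}$ block sizes $k$, the divisibility conditions characterize the existence of $t$-$(v,k,\lambda)$ designs for every $\lambda$.

*AMS 2020 subject classifications.* 05B05, 05D40, 60C05.

*Key words and phrases.* Block designs, Laplace approximation, Gaussian linearization, randomized rounding.

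**1. Introduction.** Let $2\le t<k<v$ be integers. A $t$-$(v,k,\lambda)$ *design* is a family of $k$-subsets of $[v]=\{1,\dots,v\}$, called blocks, such that every $t$-set lies in exactly $\lambda$ blocks. It is *simple* if no block is repeated. Let $b\ge1$ be the intended number of blocks, and write $(v)_i=v(v-1)\cdots(v-i+1)$. We make two assumptions.

ASSUMPTION A1. The numbers $\lambda_i=b\,(k)_i/(v)_i$, $0\le i\le t$, are integers.

(This is necessary, since in a design every $i$-set lies in $\lambda_i$ blocks. In particular, $\lambda=\lambda_t$.)

ASSUMPTION A2. We have $\varepsilon v\le k\le(1-\varepsilon)v$, where $0<\varepsilon\le1/2$.

The number $\varepsilon$ is allowed to depend on $v$.

The existence problem for designs asks when Assumption A1 is sufficient. For fixed $k$ and large $v$, sufficiency was proved by Wilson [21] for $t=2$ and by Keevash [13] for all $t$; see also [10]. For fixed $v$ and $k$ and large $\lambda$, it follows from [11, 20]. When $k$ is comparable to $v$, algebraic constructions cover special parameters, and the best general result known to us is the following, from [14].

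PROPOSITION 1.1. *There is an absolute constant $c$ such that a simple $t$-design with $b$ blocks exists whenever Assumption* A1 *holds and $\min\{b,\binom vk-b\}\ge(cv)^{ct}$.*

Its proof applies a local limit theorem to a sum of random vectors in dimension $\binom vt$, and needs many more blocks than dimensions. On the other hand, $b=(v)_t$ always satisfies Assumption A1. So the smallest admissible values of $b$, on which the existence problem depends, are left open. To reach them one needs designs with fewer blocks than there are equations. Our main result provides these.

THEOREM 1.2. *For each $t\ge2$ there is a constant $C_t$ with the following property. Suppose that Assumptions* A1 *and* A2 *hold, put $C=\varepsilon^{-C_t}$, and let*

$$v\ge C,\qquad b\ge Cv^{t-1}\log v .$$

*Then there is a $t$-$(v,k,\lambda_t)$ design with $b$ blocks. If also $b\le e^{v/C}$, there is a simple one.*

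This solves the existence problem completely for almost all pairs $(v,k)$.

COROLLARY 1.3. *For each $t\ge2$ there is $c>0$ such that, for every sufficiently large $v$ and all but at most $v^{1-c}$ values of $k$, the following holds for every $\lambda\ge1$. A $t$-$(v,k,\lambda)$ design exists if and only if*

$$\binom{k-i}{t-i}\ \text{ divides }\ \lambda\binom{v-i}{t-i},\qquad 0\le i<t .$$

*A simple one exists if and only if, in addition, $\lambda\le\binom{v-t}{k-t}$.*

PROOF. Necessity is clear. The displayed conditions are Assumption A1 for $b=\lambda\binom vt/\binom kt$. Take $\varepsilon=v^{-1/(4C_t)}$, so that $C=v^{1/4}$. Discard those $k$ that violate Assumption A2, and those for which $\gcd(v-i,k-j)>v^{1/(3t^2)}$ for some $0\le i,j<t$. Since $v-i$ has $v^{o(1)}$ divisors, at most $2\varepsilon v+v^{1-1/(3t^2)+o(1)}$ values are discarded.

For the remaining $k$ we have $\gcd((v)_t,(k)_t)\le v^{1/3}$. As $\lambda_t$ is an integer, every admissible $b$ is at least $(v)_tv^{-1/3}\ge v^{t-1/2}$, and Theorem 1.2 applies.

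For simple designs we may assume $b<\binom vk$. Then $\binom vk-b$ is also admissible. Apply Theorem 1.2 or Proposition 1.1 to the smaller of these two numbers, and pass to the complementary family if necessary. □

REMARK 1.1. Fisher's inequality gives $b\ge v$ when $t=2$. So, for fixed $\varepsilon$, Theorem 1.2 is then optimal up to the factor $\log v$. For $t\ge3$ the known lower bound is $\binom v{\lfloor t/2\rfloor}$ [19], and we do not close this gap. Nor do we treat the exceptional $k$ in Corollary 1.3, which include the parameters of Hadamard designs and projective planes.

REMARK 1.2. The analytic device resembles one of Albeverio and Liang [1]. To study the exponential of a quadratic form in a sum of independent vectors, they write it as a Gaussian average of exponentials of linear forms, which are imaginary for the negative eigenvalues. Independence then factorizes the expectation, and the Gaussian variable is restricted to the region where the factors are close to $1$.

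Lemma 3.1 involves a negative semidefinite form whose coefficient tends to infinity, so that it enforces linear equations exactly. The difficulty here is that the dimension is within a logarithmic factor of the number of summands. We overcome it by comparing the discarded region directly with the main term, which is never evaluated.

REMARK 1.3. Fourier integrals over a torus have been used for designs in [14], for partial Hadamard matrices in [5, 15], and for discrepancy in [2, 12]. Adding one point at a time by rounding is Baranyai's method [3], and rounding one binary digit at a time is taken from [18]. Lemma 3.2 uses the Prékopa–Leindler inequality in the manner of [4]. Lemma 3.3 contains Talagrand's proof of the dual Sudakov inequality; see [16]. For a single layer, Lemma 5.1 is a form of the integrality theorem of [11, 20]. The use of hypercontractivity in Proposition 5.2 is related to [7].

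We end with two examples, in which $\varepsilon$ is fixed and $v$ is large. First, there is always a simple $t$-design with exactly $(v)_t$ blocks. This is the size one would get from a sharply $t$-transitive group, although no such group need exist. Second, let $v=4n-1$ and $k=2n-1$. The Hadamard conjecture asserts that a $2$-$(v,k,n-1)$ design exists. Theorem 1.2 gives a simple $2$-$(v,k,r(n-1))$ design for every $r$ between $C\log v$ and $v$.

Sections 2–6 contain the proof of Theorem 1.2.

**2. Preparation.** We write $\|z\|$ for the distance from $z\in\mathbf R$ to the nearest integer, and $|y|$, $|y|_\infty$ for the Euclidean and maximum norms. Sets are identified with their indicator vectors. Let $\mathcal P_D(A)$ be the space of real multilinear polynomials of degree at most $D$ in the variables $x_u$, $u\in A$.

A positive constant is called *moderate* if it depends only on $t$ and $\varepsilon$ and lies between $\varepsilon^{C'}$ and $\varepsilon^{-C'}$, where $C'$ depends only on $t$.

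The *slice* $\mathcal S(n,\kappa)$ is the set of $\kappa$-subsets of an $n$-set, with the uniform measure. Let $H_D$ be the space of functions on it given by polynomials of degree at most $D$. Throughout, $D\le t-1$.

We use two published results. The first is the Prékopa–Leindler inequality; see [9]. The second follows from the logarithmic Sobolev inequality of Lee and Yau [17] and the hypercontractivity theorem of [6]; see [8].

PROPOSITION 2.1. *If $f,g,h\ge0$ are measurable functions on a Euclidean space and $h((z+z')/2)^2\ge f(z)g(z')$ for all $z,z'$, then $(\int h)^2\ge\int f\int g$.*

PROPOSITION 2.2. *There is a moderate $R\ge1$ such that $Ef^4\le R(Ef^2)^2$ for all $f\in H_D$, whenever $\varepsilon n\le\kappa\le(1-\varepsilon)n$.*

We shall build the design one point at a time. After $m$ steps we have sets $X_1,\dots,X_b\subset[m]$ such that

$$0\le k-|X_j|\le v-m,\qquad \#\{j:S\subset X_j\}=\lambda_{|S|}\quad\text{for all }S\subset[m],\ |S|\le t. \tag{2.1}$$

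For $m=0$ this is trivial, and for $m=v$ it says that we have a design. For $m<v$ and $X\subset[m]$, put

$$p(X)=\frac{k-|X|}{v-m},\qquad a(X)=\big(1_{\{S\subset X\}}\big)_{S\subset[m],\,|S|\le t-1},$$

and let $p_j=p(X_j)$, $a_j=a(X_j)$. If $|S|=i\le t-1$, the coordinate $S$ of $\sum_jp_ja_j$ equals

$$\frac{(k-i)\lambda_i-(m-i)\lambda_{i+1}}{v-m}=\lambda_{i+1},$$

because $(k-i)\lambda_i=(v-i)\lambda_{i+1}$. In particular, $\sum_jp_ja_j$ is an integer vector. Suppose that $x\in\{0,1\}^b$ satisfies

$$\sum_jx_ja_j=\sum_jp_ja_j,\qquad x_j=p_j\ \text{ whenever }p_j\in\{0,1\}. \tag{2.2}$$

Adding the point $m+1$ to those $X_j$ with $x_j=1$ then gives (2.1) for $m+1$. When $m=v-1$, we simply take $x=p$.

So we have to solve (2.2), and to do so randomly enough that it remains solvable at later steps. Section 3 treats the symmetric case, and Section 4 reduces the general case to it. Section 5 supplies the arithmetic facts that are needed, and Section 6 runs the construction.

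**3. Signs.** All constants in this section are absolute, and $c_0>0$ is sufficiently small. Let $a_1,\dots,a_N\in\{0,1\}^d$ satisfy $\sum_ja_j\in2\mathbf Z^d$. Let $|\cdot|_*$ be a Euclidean seminorm on $\mathbf R^d$, and let $\ell,\alpha,L>0$ satisfy

$$\ell\ge\log(2dN),\qquad \alpha\ell\le c_0,\qquad L\ge d\ell/c_0. \tag{3.1}$$

We impose the following conditions for all $\theta\in\mathbf R^d$.

(B1) $\langle a_j,\theta\rangle^2\le\alpha|\theta|_*^2$ for every $j$.

(B2) If $\sum_j\|\langle a_j,\theta\rangle\|^2<L$, there is $\psi\in\mathbf Z^d$ with $|\theta-\psi|_*^2\le\sum_j\|\langle a_j,\theta\rangle\|^2$.

Let $\xi_1,\dots,\xi_N$ be independent uniform signs. We want to understand their law given the event

$$\Sigma=\Big\{\sum_j\xi_ja_j=0\Big\}.$$

Let $V$ and $\Lambda$ be the images of $\mathbf R^d$ and $\mathbf Z^d$ under the map $\theta\mapsto(\langle a_j,\theta\rangle)_j$. We may assume $V\ne\{0\}$. Then $\Lambda\subset\mathbf Z^N$ is a lattice of full rank in $V$.

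LEMMA 3.1. *For any functions $f_j$ on $\{\pm1\}$,*

$$E\Big[\prod_jf_j(\xi_j);\Sigma\Big]=\frac1{\operatorname{vol}(V/\Lambda)}\int_{V/\Lambda}\prod_jE\big[f_j(\xi_j)e^{i\pi y_j\xi_j}\big]\,dy .$$

PROOF. Let $\Pi$ be the orthogonal projection onto $V$, and let $Y$ be a standard Gaussian vector in $V$. Then

$$e^{-\pi^2\beta^2|\Pi\xi|^2/2}=E^Y\big[e^{i\pi\beta\langle Y,\xi\rangle}\big].$$

By independence,

$$E\Big[e^{-\pi^2\beta^2|\Pi\xi|^2/2}\prod_jf_j(\xi_j)\Big]=E^Y\Big[\prod_jE\big[f_j(\xi_j)e^{i\pi\beta Y_j\xi_j}\big]\Big].$$

The last product is a $\Lambda$-periodic function of $\beta Y$, since every vector of $\Lambda$ has even coordinate sum. Now let $\beta\to\infty$. The Gaussian factor on the left tends to $1_\Sigma$, and $\beta Y$ becomes uniformly distributed modulo $\Lambda$. □

We next construct a majorant for the factors. Put $\delta=1/200$ and $y_0=1/2-2\delta$. Let $g(s)=-\log\cos(\pi\sqrt s)$ on $[0,y_0^2]$. Continue $g$ along its tangent line up to $s=1/4$, and let $g=+\infty$ beyond that point. Then $g$ is convex and $g(0)=0$. Put $\varphi(y)=g(y^2)$ and $\varphi_{\max}=\varphi(1/2)$. For $|y|\le1/2$ we have

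$$4y^2\le\varphi(y)\le-\log\cos\pi y,\qquad \varphi(y)\ge4\log2\ \text{ if }|y|\ge y_0 .$$

Convexity and superadditivity of $g$ give

$$\varphi(y)+\varphi(y')\ge2\varphi\Big(\frac{y+y'}2\Big)+2\varphi\Big(\frac{y-y'}2\Big). \tag{3.2}$$

There are also $u_0,C_1>0$, with $C_1u_0^2\le1/2$, such that

$$|\cosh(u+i\pi y)|\le\cosh u\cdot e^{-(1-C_1u^2)\varphi(\|y\|)},\qquad |u|\le u_0,\ y\in\mathbf R. \tag{3.3}$$

To see this, note that $|\cosh(u+i\pi y)|^2/\cosh^2u\le\cos^2\pi y+u^2\sin^2\pi y$. Choose $y_1<1/2$ and $u_0$ with $\cos^2\pi y_1+u_0^2\le e^{-2\varphi_{\max}}$. This settles the case $\|y\|\ge y_1$. For $\|y\|\le y_1$, use $1+z\le e^z$ and choose $C_1$ so that $\tan^2\pi y\le2C_1\varphi(\|y\|)$ there. Finally, decrease $u_0$ if necessary.

For $\mu\in[1/2,1]^N$, let

$$\Phi_\mu(y)=\sum_j\mu_j\varphi(y_j),\qquad I_\mu=\int_Ve^{-\Phi_\mu(y)}\,dy .$$

LEMMA 3.2. *If $\mathcal K$ is a convex subset of a translate of $V$, then*

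$$\int_{\mathcal K}e^{-\Phi_\mu}\le e^{-\inf_{\mathcal K}\Phi_\mu}I_\mu .$$

PROOF. Say $\mathcal K\subset r+V$. For $y,y'\in\mathcal K$, (3.2) gives

$$\Phi_\mu(y)+\Phi_\mu(y')\ge2\inf_{\mathcal K}\Phi_\mu+2\Phi_\mu((y-y')/2).$$

Apply Proposition 2.1 on $V$ to the functions $f(z)=(1_{\mathcal K}e^{-\Phi_\mu})(r+z)$, $f(-z)$ and $\exp(-\inf_{\mathcal K}\Phi_\mu-\Phi_\mu(z))$. □

Put

$$s(y)=\sum_j\|y_j\|^2,\qquad s_0=\min\{L,\delta^2/\alpha\},\qquad \Omega=\{y\in V:|y|_\infty\le\delta\}.$$

By (3.1), $s_0\ge\delta^2\ell/c_0$. By (B1) and (B2),

$$y\in V,\ s(y)<s_0\quad\Longrightarrow\quad y\in\Lambda+\Omega. \tag{3.4}$$

LEMMA 3.3. *For $s\ge s_0$, the set $\{y\in V:s(y)<2s\}$ is covered, modulo $\Lambda$, by at most $e^{s/2}$ cubes $z+[-\delta,\delta]^N$.*

PROOF. If $2s>L$, take a grid of mesh $\delta/d$ in $\mathbf R^d/\mathbf Z^d$. It gives a cover of all of $V/\Lambda$ by $(200d)^d\le e^{L/4}$ cubes.

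Let $2s\le L$. Give $V$ the quotient norm induced by $|\cdot|_*$. By (B1), this is a Euclidean norm with $|y|_\infty^2\le\alpha|y|_*^2$. By (B2), it suffices to cover the ball $\{|y|_*^2<2s\}$.

Let $Z$ be a standard Gaussian vector in $(V,|\cdot|_*)$. Then $E|Z|_\infty\le\sqrt{2\alpha\log 2N}\le\sqrt{2c_0}$. With $T=\delta/(4\sqrt{2c_0})$, the event $\{|TZ|_\infty<\delta/2\}$ has probability at least $1/2$. For $z$ in the ball, a Gaussian shift and symmetry give

$$P(|TZ-z|_\infty<\delta/2)=e^{-|z|_*^2/(2T^2)}E\big[\cosh(\langle z,Z\rangle_*/T);|TZ|_\infty<\delta/2\big]\ge\tfrac12e^{-s/T^2}.$$

These events are disjoint for points $z$ at mutual distance at least $\delta$ in the maximum norm. A maximal set of such points therefore has at most $2e^{s/T^2}\le e^{s/2}$ elements, and it gives the required cover. □

PROPOSITION 3.4. *Let $\eta=e^{-4\varphi_{\max}}/4$. For every $\mu\in[1/2,1]^N$,*

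$$\int_{(V/\Lambda)\setminus\Omega}\exp\Big(-\sum_j\mu_j\varphi(\|y_j\|)\Big)\,dy\le\eta I_\mu,\qquad \int_\Omega e^{-\Phi_\mu}\ge(1-\eta)I_\mu .$$

PROOF. The torus is covered by the convex cells $V\cap(r+[-\frac12,\frac12]^N)$, with one $r$ from each class of $\mathbf Z^N/\Lambda$. On such a cell the integrand is $e^{-\Phi_\mu(y-r)}$.

For $r=0$, the part of the cell outside $\Omega$ is the union of $2N$ convex sets, on each of which some $\pm y_j$ exceeds $\delta$. There $\Phi_\mu\ge2s(y)\ge2s_0$, by (3.4). By Lemma 3.2, this part contributes at most $2Ne^{-2s_0}I_\mu$. This also gives the second assertion.

For a nonempty cell with $r\notin\Lambda$, let $y^r$ be a point of the cell where the integrand is largest. The cell does not meet $\Lambda+\Omega$, so $s(y^r)\ge s_0$. By Lemma 3.2, it contributes at most

$$I_\mu\,e^{-s(y^r)}\prod_je^{-\varphi(\|y^r_j\|)/4}. \tag{3.5}$$

Consider the cells for which $y^r$ lies, modulo $\Lambda$, in a given cube $z+[-\delta,\delta]^N$. Choose their representatives $r$ so that $y^r$ lies in the cube itself. Then $r_j$ is determined unless $[z_j-\delta,z_j+\delta]$ contains a point of $\mathbf Z+1/2$. In that case $r_j$ has two possible values, and the $j$th factor of the product in (3.5) is at most $1/2$. So the sum of these products over the cube is at most $1$.

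By Lemma 3.3, the cells with $s\le s(y^r)<2s$ therefore contribute at most $e^{-s/2}I_\mu$. Summing over $s=2^is_0$, $i\ge0$, we get the total bound

$$(2Ne^{-2s_0}+2e^{-s_0/2})I_\mu .$$

This is at most $\eta I_\mu$ when $c_0$ is small. □

We arrive at the result of this section.

THEOREM 3.5. *The event $\Sigma$ has positive probability. There is an absolute constant $K\ge1$ such that*

$$E\big[e^{\langle u,\xi\rangle}\mid\Sigma\big]\le e^{K|u|^2},\qquad u\in\mathbf R^N. \tag{3.6}$$

*Moreover, given $\Sigma$, any prescribed values of at most four of the signs occur with probability at least $1/40$.*

PROOF. Let $I$ be the value of $I_\mu$ for $\mu=(1,\dots,1)$, and let $J=I/\operatorname{vol}(V/\Lambda)$. On $\Omega$ we have $\prod_j\cos\pi y_j=\prod_je^{-\varphi(y_j)}$. So Lemma 3.1 and Proposition 3.4 give

$$(1-2\eta)J\le P(\Sigma)\le(1+\eta)J .$$

If $|S|\le4$ and $\zeta\in\{\pm1\}^S$, the integrand for the event $\{\xi_S=\zeta\}\cap\Sigma$ has real part

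$$2^{-|S|}\cos\Big(\pi\sum_{j\in S}\zeta_jy_j\Big)\prod_{j\notin S}\cos\pi y_j .$$

Hence this event has probability at least

$$2^{-4}\big((1-\eta)\cos4\pi\delta-e^{4\varphi_{\max}}\eta\big)J\ge J/32 .$$

This proves the last assertion.

Now let $|u|_\infty\le u_0$ and $\mu_j=1-C_1u_j^2$. By (3.3) and Proposition 3.4,

$$E\big[e^{\langle u,\xi\rangle};\Sigma\big]\le(1+\eta)e^{|u|^2/2}I_\mu/\operatorname{vol}(V/\Lambda),\qquad I_\mu\le e^{C_1\varphi_{\max}|u|^2}I .$$

For a general $u$, bound $u_j\xi_j$ by $u_j^2/u_0$ whenever $|u_j|>u_0$. It follows that the left side of (3.6) is always at most $2e^{K'|u|^2}$, for an absolute $K'$. This gives (3.6) for $|u|\ge1$. For $0<|u|<1$, use the symmetry of the conditional law and the inequality $\cosh z\le1+|u|^2\cosh(z/|u|)$. □

**4. Rounding.** Let $b\ge2$, let $a_1,\dots,a_b\in\{0,1\}^d$, and let $p\in[0,1]^b$ satisfy $\sum_jp_ja_j\in\mathbf Z^d$. Given $x\in[0,1]^b$, we call an index $j$ *free* if $0<x_j<1$. Let $F_0$ be the set of indices that are free for $p$. Assume (3.1) with $N=2b$, and (B1) for all $j\in F_0$.

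We call $F\subset F_0$ *rich* if the vectors $a_j$, $j\in F$, satisfy (B2). Adding or repeating vectors preserves (B2). Fix a partition $[b]=G_1\cup G_2$, and write $w(x)=x(1-x)$.

We describe a random procedure that either stops or produces a solution of (2.2). To *test* $G_i$ means to stop unless the currently free indices in $G_i$ form a rich set.

The procedure begins at $p$ by testing $G_1$. If it continues, $F_0$ is rich. Then the integer vector $z=\sum_{j\in F_0}p_ja_j$ is an integer combination of the $a_j$, $j\in F_0$. Otherwise some $\theta$ would have integer inner product with all these $a_j$ but not with $z$. By (B1) and (B2), however, such a $\theta$ has the same inner products with these $a_j$ as some $\psi\in\mathbf Z^d$, which is a contradiction.

The real solutions of (2.2) thus form a rational affine space containing an integer point. Points with dyadic coordinates are dense in it. Choose such a point $x$ with

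$$\frac{x_j}{p_j},\ \frac{1-x_j}{1-p_j}\in[e^{-1/b},e^{1/b}],\qquad j\in F_0. \tag{4.1}$$

Let $h\le1/4$ be a power of two with $x\in(h\mathbf Z)^b$. We perform the following *round* at the scales $h,2h,\dots,1/2$ in turn.

*Round at scale $h$.* Test $G_1$ if $h\le1/4$, and test $G_2$ if $h=1/2$. Form a list containing once each $j$ with $x_j/h$ odd, and twice each free $j\in G_1$ with $x_j/h$ even. Attach signs to the entries of the list, uniformly subject to the signed sum of the corresponding $a_j$ being zero. Add to $x_j$ the quantity $\Delta_j$, equal to $h$ times the sum of the signs attached to $j$.

The list contains the tested set. The sum of the listed vectors is congruent modulo $2$ to $h^{-1}\sum_jx_ja_j$, which is even. So Theorem 3.5 applies. It gives, conditionally on the past,

$$E\exp\Big(\sum_ju_j\Delta_j\Big)\le\exp\Big(2Kh^2\sum_{j\text{ listed}}u_j^2\Big). \tag{4.2}$$

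The round preserves the equations (2.2), and the new point lies in $(2h\mathbf Z\cap[0,1])^b$. If all rounds are completed, we speak of *success*. The final point $x$ then belongs to $\{0,1\}^b$.

PROPOSITION 4.1. *Let $q=11K$. For any positive functions $g_j$ on $\{0,1\}$,*

$$E\Big[\prod_jg_j(x_j);\text{success}\Big]\le e\prod_j\big((1-p_j)g_j(0)^q+p_jg_j(1)^q\big)^{1/q}.$$

PROOF. Put $l_j(x)=(1-x)g_j(0)^q+xg_j(1)^q$ and $\beta_j(x)=l_j'/l_j(x)$, and define

$$U_j(x,h)=\log l_j(x)-\tfrac1{16}h^2\beta_j(x)^2\,1_{\{0<x<1\}} .$$

For an index that is not listed, $U_j(x_j,2h)\le U_j(x_j,h)$. For a listed index, with $\beta_j=\beta_j(x_j)$, we claim that

$$U_j(x_j+\Delta_j,2h)\le U_j(x_j,h)+\beta_j\Delta_j-\tfrac3{16}h^2\beta_j^2 .$$

If $\Delta_j=0$, this is an equality. Otherwise $|\Delta_j|\ge h$. Also $|\beta_j\Delta_j|<1$, because $l_j$ is positive at both points $x_j\pm\Delta_j\in[0,1]$. The claim then follows from $\log(1+z)\le z-z^2/4$ for $|z|<1$.

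Since $2K/q^2\le3/(16q)$, (4.2) shows that $\exp(q^{-1}\sum_jU_j)$, set to zero after a stop, is a supermartingale. On success its final value is $\prod_jg_j(x_j)$. By (4.1), its initial value is at most $e\prod_jl_j(p_j)^{1/q}$. □

PROPOSITION 4.2. *Let $c_1=1/(360K)$, $G\in\{G_1,G_2\}$, $\omega\in[0,1]^b$ and $s\ge0$. The probability that the procedure stops at a test of $G$ at which $\sum_{j\in G,\ j\text{ free}}\omega_j\le s$ is at most*

$$\exp\Big(s-c_1\sum_{j\in G}\omega_jw(p_j)\Big).$$

PROOF. If this happens at the initial test, the bound is at least $1$. Otherwise, let $W_h=\sum_{j\in G}\omega_jw(x_j)$ at the start of the round at scale $h$.

Consider a round that precedes a test of $G$. Either $G=G_1$ and $h\le1/8$, or $G=G_2$, $h\le1/4$ and no index of $G$ is listed twice. In both cases, each listed $j\in G$ satisfies $w(x_j)\ge h/2$ and $\Delta_j^2\le\frac83hw(x_j)$. Hence

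$$W_{2h}\ge(1-\tfrac83h)W_h+\sum_{j\in G}\omega_j(1-2x_j)\Delta_j .$$

For $0<\mu\le1/(12K)$, (4.2) gives, conditionally on the past,

$$Ee^{-\mu W_{2h}}\le\exp\big(-\mu(1-\tfrac83h)W_h+4K\mu^2hW_h\big)\le e^{-\mu(1-3h)W_h}.$$

Define $\mu_{1/2}=1/(12K)$ and $\mu_h=(1-3h)\mu_{2h}$. Then $\mu_h\ge1/(120K)$ for all $h$, and $e^{-\mu_hW_h}$ is a supermartingale up to the last test of $G$.

By (4.1), the initial value of $W$ is at least $\frac13\sum_{j\in G}\omega_jw(p_j)$. On the event in question, $W_h\le s$ at the stop. Optional stopping and Markov's inequality complete the proof. □

PROPOSITION 4.3. *If $i\ne j$ and $p_i,p_j\in[\varepsilon/2,1-\varepsilon/2]$, then*

$$P(\text{success},\ x_i=x_j)\le1-(\varepsilon/32)^6 .$$

PROOF. Let $h_0$ be the power of two in $(\varepsilon/32,\varepsilon/16]$. The rounds at scales below $h_0$ move a coordinate by less than $2h_0$ in total. By (4.1), $i$ and $j$ are still free after these rounds.

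At most $\log_2(32/\varepsilon)$ rounds remain. In each one that is performed, with conditional probability at least $1/40$, all signs attached to $i$ are $+1$ and all signs attached to $j$ are $-1$. If this happens every time, success forces $x_i=1$ and $x_j=0$. □

**5. Slices.** To verify (B2), we need to know that a polynomial whose values are nearly integers is close to a polynomial with integer coefficients. We start with the exact statement.

LEMMA 5.1. *Let $l\le r$ be integers. Suppose that $f\in\mathcal P_D(A)$ takes integer values on all $X\subset A$ with $l\le|X|\le r$. Then $f$ agrees on these sets with an element of $\mathcal P_D(A)$ having integer coefficients.*

PROOF. We use induction on $|A|$, for all $D,l,r$. The assertion is clear if there are no such sets, if $A=\varnothing$, or if $D=0$. Otherwise fix $u\in A$, put $A'=A\setminus\{u\}$, and write $f=f_0+x_uf_1$ with $f_0\in\mathcal P_D(A')$ and $f_1\in\mathcal P_{D-1}(A')$.

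The polynomial $f_1$ is integer-valued on the subsets of $A'$ with size in $[l,r-1]$. By induction, it agrees there with some $g_1\in\mathcal P_{D-1}(A')$ having integer coefficients. (Take $g_1=0$ if $l=r$.) Put

$$g(X')=f_0(X')+(f_1-g_1)(X')\,\frac{r-|X'|}{r-l+1},\qquad X'\subset A' .$$

This function has degree at most $D$. Checking the cases $u\in X$ and $u\notin X$, we find that

$$(f-x_ug_1)(X)=g(X\cap A')\qquad\text{whenever }l\le|X|\le r .$$

So $g$ is integer-valued on the subsets of $A'$ with size in $[l-1,r]$. Apply the induction hypothesis to $g$. □

Now work on $\mathcal S(n,\kappa)$ with $\varepsilon n\le\kappa\le(1-\varepsilon)n$. Let $|f|_2=(Ef^2)^{1/2}$, and let $H_D^{\mathbf Z}$ be the group of integer-valued elements of $H_D$. For $f\in H_D$, put

$$e(f)=(E\|f\|^2)^{1/2},\qquad \rho(f)=\min\{|f-\psi|_2:\psi\in H_D^{\mathbf Z}\}.$$

Both quantities are subadditive and invariant under permutations of the $n$ points. Proposition 2.2 has two consequences:

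$$|\psi|_2\ge R^{-1/2}\qquad\text{for all nonzero }\psi\in H_D^{\mathbf Z}, \tag{5.1}$$

$$\rho(f)\le(8R)^{-1/2}\quad\Longrightarrow\quad\rho(f)\le\sqrt2\,e(f). \tag{5.2}$$

The first holds because $\psi^2\le\psi^4$. For the second, apply $\|z\|^2\ge z^2-4z^4$ to $f-\psi$, where $\psi$ is a nearest element of $H_D^{\mathbf Z}$.

PROPOSITION 5.2. *There is a moderate $\gamma\le1/(20\sqrt R)$ such that, if $n\ge1/\gamma$, $f\in H_D$ and $e(f)\le\gamma$, then $\rho(f)\le2e(f)$.*

PROOF. We use induction on $D$, the case $D=0$ being trivial. Write $e=e(f)$ and $f^\sigma(X)=f(\sigma X)$. Note that $e(f-f^\sigma)\le2e$ for every permutation $\sigma$.

First let $\tau$ be the transposition of $u$ and $u'$. Then $f-f^\tau=(x_u-x_{u'})f'$, where $f'$ has degree at most $D-1$ in the other variables. The event $x_u\ne x_{u'}$ has probability at least $\varepsilon$. Given this event, the other variables are uniform on $\mathcal S(n-2,\kappa-1)$. On that slice, therefore, $e(f')\le2e/\sqrt\varepsilon$. For a suitable moderate $\gamma$, the induction hypothesis applies to $f'$, with $\varepsilon/2$ in place of $\varepsilon$. Multiplying the resulting approximation by $x_u-x_{u'}$, we get

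$$\rho(f-f^\tau)\le2e(f-f^\tau)\le4e .$$

Next we claim that $\rho(f-f^\sigma)\le3e$ for every $\sigma$. Suppose that this holds for $\sigma$, and let $\tau$ be a transposition. From

$$f-f^{\tau\sigma}=(f-f^\sigma)+(f-f^\tau)^\sigma \tag{5.3}$$

we get $\rho(f-f^{\tau\sigma})\le7e\le(8R)^{-1/2}$. By (5.2), this improves to $2\sqrt2\,e\le3e$. Since transpositions generate all permutations, the claim follows.

Choose $\psi_\sigma\in H_D^{\mathbf Z}$ within distance $3e$ of $f-f^\sigma$. Identity (5.3) holds for arbitrary permutations $\sigma,\tau$. Together with (5.1) and $9e<R^{-1/2}$, it gives

$$\psi_{\tau\sigma}=\psi_\sigma+(\psi_\tau)^\sigma .$$

Let $\bar\psi$ be the average of $\psi_\tau$ over all $\tau$. Averaging the last identity, we obtain $\bar\psi-\bar\psi^\sigma=\psi_\sigma$. Permutations act transitively on the slice, so $\bar\psi$ is integer-valued up to an additive constant. Also $|f-Ef-\bar\psi|_2\le3e$.

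Thus $f=\psi+r+g$, where $\psi\in H_D^{\mathbf Z}$, $r\in[-\frac12,\frac12]$ is a constant, and $|g|_2\le3e$. Then $|r|=e(r)\le4e$, so $\rho(f)\le7e$. One more application of (5.2) finishes the proof. □

We return to the notation of Section 2. For $0\le m\le v-2$, let $\nu$ be the law of $B'\cap[m]$, where $B'$ is a uniform $(k-1)$-subset of $[v]\setminus\{m+1,m+2\}$. Its support is

$$\mathcal X=\{X\subset[m]:0<p(X)<1\}.$$

From now on, $R$ and $\gamma$ are the constants for degree $t-1$ and density parameter $\varepsilon/2$, and $M=v^{t-1}$. The results of this section take the following form.

COROLLARY 5.3. *Let $v$ exceed a moderate constant, and let $\theta\in\mathcal P_{t-1}([m])$.*

(a) *$\theta(X)^2\le M\,E^\nu\theta^2$ for every $X\in\mathcal X$.*

(b) *$E^\nu\theta^4\le R(E^\nu\theta^2)^2$.*

(c) *If $E^\nu\|\theta\|^2\le\gamma^2$, there is $\psi\in\mathcal P_{t-1}([m])$ with integer coefficients such that $E^\nu(\theta-\psi)^2\le4E^\nu\|\theta\|^2$.*

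PROOF. Regard $\theta$ as a function on $\mathcal S(v-2,k-1)$. Then (b) is Proposition 2.2.

The sum of the squares of an orthonormal basis of $H_{t-1}$ is invariant under permutations. It is therefore constant, and equal to $\dim H_{t-1}\le M$. The Cauchy–Schwarz inequality gives (a).

For (c), take a nearest $\psi\in H_{t-1}^{\mathbf Z}$ and use Proposition 5.2. By (5.1), $\psi$ is unique. Hence, like $\theta$, it is invariant under permutations of $[v]\setminus[m+2]$. Average a polynomial representing $\psi$ over these permutations. A monomial of degree $i$ in the permuted variables becomes a polynomial of degree $i$ in their sum, which equals $k-1-\sum_{u\le m}x_u$. So $\psi$ is represented by an element of $\mathcal P_{t-1}([m])$ that is integer-valued on $\mathcal X$. Now apply Lemma 5.1. □

**6. Designs.** We carry out the construction of Section 2, solving (2.2) for $m=0,\dots,v-2$ by the procedure of Section 4. We take $|G_1|,|G_2|\ge b/3$.

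A vector $\theta\in\mathbf R^d$, where $d\le M$ is the length of $a(X)$, is identified with an element of $\mathcal P_{t-1}([m])$. Thus $\langle a(X),\theta\rangle=\theta(X)$. Define the moderate constants

$$T=2\sqrt R,\qquad \gamma_1=\min\Big\{\gamma,\frac1{4(T+1)}\Big\},\qquad c_2=\min\Big\{\frac{\gamma_1^2}2,\frac1{4R}\Big\},\qquad c_3=\frac{c_1c_2\varepsilon}{48},$$

and put

$$|\theta|_*^2=\frac{c_3b}{16}E^\nu\theta^2,\qquad \alpha=\frac{16M}{c_3b},\qquad \ell=\log(4bM),\qquad L=\frac{M\ell}{c_0}.$$

Condition (B1) for the free indices is Corollary 5.3(a).

The hypotheses of Theorem 1.2 imply $b/(M\ell)\ge C/(2t+1)$, since $b/\log(4bM)$ increases with $b$. So, if $C_t$ is large enough, (3.1) holds and $L\le c_3b/2$.

LEMMA 6.1. *For each $m\le v-2$ there is a family $\mathcal W_m$ of at most $2v^{tM}$ functions $\omega:\mathcal X\to[0,1]$, each with $E^\nu\omega\ge c_2$, that has the following property. A set $F$ of free indices is rich whenever*

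$$\sum_{j\in F}\omega(X_j)\ge c_3b\qquad\text{for all }\omega\in\mathcal W_m .$$

PROOF. We use two kinds of functions.

First, take a grid in $\mathbf R^d/\mathbf Z^d$ of mesh at most $c_3/(2M)$. For each grid point $\tilde\theta$ with $E^\nu\|\tilde\theta\|^2\ge c_2$, include $\omega=\|\tilde\theta\|^2$.

Second, take a net of mesh $1/(4\sqrt M)$, with at most $(1+8\sqrt M)^M$ points, in the unit sphere of the space of restrictions of $\mathcal P_{t-1}([m])$ to $\mathcal X$, normed by $L^2(\nu)$. For each net point $\tilde f$, include the indicator $\omega$ of $\{1/2\le|\tilde f|\le T\}$. By Corollary 5.3(b) and the Paley–Zygmund and Chebyshev inequalities,

$$E^\nu\omega\ge\frac9{16R}-\frac1{4R}\ge c_2 .$$

Since $v\ge C$, there are at most $v^{tM}$ functions of each kind.

Suppose now that $F$ satisfies the stated inequalities, and let $\theta$ be given. If $E^\nu\|\theta\|^2>\gamma_1^2$, take a nearest grid point $\tilde\theta$. Then $\|\theta\|^2$ and $\|\tilde\theta\|^2$ differ by at most $c_3/2$ everywhere. So $\|\tilde\theta\|^2\in\mathcal W_m$, and

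$$\sum_{j\in F}\|\theta(X_j)\|^2\ge c_3b/2\ge L .$$

Condition (B2) is vacuous for this $\theta$.

Otherwise Corollary 5.3(c) gives $\psi\in\mathbf Z^d$ such that $\sigma=(E^\nu(\theta-\psi)^2)^{1/2}\le2\gamma_1$. We may assume $\sigma>0$. By Corollary 5.3(a), $f=(\theta-\psi)/\sigma$ is uniformly within $1/4$ of a net point on $\mathcal X$. So $1/4\le|f(X_j)|\le T+1$ for at least $c_3b$ indices $j\in F$. Since $\sigma(T+1)\le1/2$, these indices satisfy $\|\theta(X_j)\|\ge\sigma/4$. Hence

$$\sum_{j\in F}\|\theta(X_j)\|^2\ge c_3b\sigma^2/16=|\theta-\psi|_*^2 .\qquad\square$$

Let $\mathcal A_m$ be the event that the first $m$ steps succeed, and let $X_j^m$ be the sets they produce. Let $B$ be a uniform $k$-subset of $[v]$. Note that $p(X)=P(m+1\in B\mid B\cap[m]=X)$.

LEMMA 6.2. *For any positive functions $f_j$ on the subsets of $[m]$,*

$$E\Big[\prod_jf_j(X_j^m);\mathcal A_m\Big]\le e^m\prod_j\big(Ef_j(B\cap[m])^q\big)^{1/q}.$$

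PROOF. The case $m=0$ is trivial. To pass from $m$ to $m+1$, apply Proposition 4.1 conditionally on the first $m$ steps. At the cost of a factor $e$, this replaces $f_j$ by

$$f_j^-(X)=\big((1-p(X))f_j(X)^q+p(X)f_j(X\cup\{m+1\})^q\big)^{1/q}.$$

Finally, $Ef_j^-(B\cap[m])^q=Ef_j(B\cap[m+1])^q$. □

PROPOSITION 6.3. *The construction succeeds with probability at least $3/4$.*

PROOF. Fix $m\le v-2$, $G\in\{G_1,G_2\}$ and $\omega\in\mathcal W_m$. Put $\chi(X)=\omega(X)w(p(X))$ for $X\in\mathcal X$, and $\chi(X)=0$ otherwise. We have

$$w(p(X))=\frac{v-m-1}{v-m}\,P(m+1\in B,\ m+2\notin B\mid B\cap[m]=X).$$

Consequently,

$$E\chi(B\cap[m])=\frac{v-m-1}{v-m}\cdot\frac{k(v-k)}{v(v-1)}\,E^\nu\omega\ge\frac{\varepsilon c_2}4 .$$

Consider the event that step $m+1$ stops at a test of $G$ at which the sum of $\omega(X_j^m)$ over the free $j\in G$ is less than $c_3b$. By Proposition 4.2 and Lemma 6.2, its probability is at most

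$$e^{c_3b}E\Big[\prod_{j\in G}e^{-c_1\chi(X_j^m)};\mathcal A_m\Big]\le e^{c_3b+v}\big(Ee^{-qc_1\chi(B\cap[m])}\big)^{|G|/q}.$$

Since $qc_1\chi\le1$, and $e^{-z}\le1-z/2$ on $[0,1]$, the right side is at most

$$\exp\Big(c_3b+v-\frac b3\cdot\frac{c_1c_2\varepsilon}8\Big)=e^{v-c_3b}.$$

By Lemma 6.1, every stop gives rise to one of these events. So the probability of a stop is at most

$$4v\cdot v^{tM}e^{v-c_3b}.$$

As $v\le M$ and $b\ge CM\log v$, this is at most $1/4$ when $C_t$ is large enough. □

On success, (2.1) holds with $m=v$, and we have a design with $b$ blocks.

It remains to exclude repeated blocks when $b\le e^{v/C}$. For $m\le\varepsilon v/2$, Assumption A2 ensures that every $p_j$ lies in $[\varepsilon/2,1-\varepsilon/2]$. Apply Proposition 4.3 at each of these steps. The probability that the construction succeeds and two blocks coincide is at most

$$b^2\big(1-(\varepsilon/32)^6\big)^{\varepsilon v/2},$$

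which is at most $1/4$ when $C_t$ is large enough. Hence the construction gives a simple design with probability at least $1/2$. Theorem 1.2 is proved. □
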